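\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\UU}{\mathscr{U}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\nt}{\big|^{\rm n.t.}_{\partial\Omega}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Poisson semigroups in Lipschitz domains]
{The Poisson semigroup of an elliptic system in a Lipschitz domain: its generator and its range of exponents}
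\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35J47, 35J57, 47D06. Secondary: 35J58, 42B37.}
\keywords{Poisson semigroup, infinitesimal generator, weakly elliptic system, Lipschitz domain, square function, Lam\'e system, maximum principle}

\begin{abstract}
Let $L$ be a homogeneous weakly elliptic system of even order with constant complex coefficients, and let $\Omega\subset\R^n$ be a graph Lipschitz domain. Assuming only that the $L^p$-Dirichlet problem is well-posed, we prove that the Poisson semigroup is generated by the Dirichlet-to-Normal map, defined on the data for which the Regularity problem is solvable. In the half-space these data fill the whole Sobolev space. The proof rests on square function estimates and a Fatou theorem which require no symmetry. We then show that, for $n\geq4$, the $L^p$-Dirichlet problem is well-posed for all real symmetric strongly elliptic second-order systems in all graph Lipschitz domains if and only if $2\leq p\leq 2(n-1)/(n-3)$. Thus the exponent found by Shen is optimal. The examples also show that the Agmon--Miranda maximum principle fails for such systems in bounded Lipschitz domains, already for a Lam\'e system in $\R^4$.
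\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Fix integers $n\geq2$ and $m,M\geq1$, put $d:=n-1$, and write points of $\R^n$ as $X=(x,x_n)$ with $x\in\R^d$. Consider the system
\begin{equation}\label{L}
L:=\sum_{|\alpha|=2m}A_\alpha\partial^\alpha,\qquad A_\alpha\in\C^{M\times M},
\end{equation}
and set $L(\zeta):=\sum A_\alpha\zeta^\alpha$. We always assume that $L$ is {\tt weakly elliptic}: $\det L(\zeta)\neq0$ for $\zeta\in\R^n\setminus\{0\}$. We call $L$ {\tt strongly elliptic} if ${\rm Re}\langle L(\zeta)\eta,\eta\rangle>0$ for all nonzero $\zeta\in\R^n$ and $\eta\in\C^M$, and {\tt real symmetric} if every $A_\alpha$ is a real symmetric matrix.

Let $\varphi:\R^d\to\R$ be Lipschitz with constant $\Lambda$, fix $\kappa>0$ with $\kappa\Lambda<1$, and define
\[
\Omega:=\{(x,x_n):\,x_n>\varphi(x)\},\qquad
\Gamma(x):=\{(y,\varphi(x)+t):\,|y-x|<\kappa t\}.
\]
Functions on $\partial\Omega$ are regarded as functions of $x\in\R^d$. Accordingly, $L^p$ and the Sobolev spaces $L^p_k$ are taken over $\R^d$, with $1<p<\infty$ throughout. The nontangential maximal function and the area function of $w$ are
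\[
\N w(x):=\sup_{\Gamma(x)}|w|,\qquad
\mathcal{A}w(x):=\Big(\int_{\Gamma(x)}\frac{|w(y,y_n)|^2}{(y_n-\varphi(x))^{n-2}}\,dy\,dy_n\Big)^{1/2},
\]
and $w\nt(x)$ is the limit of $w$ at the vertex of $\Gamma(x)$, taken within $\Gamma(x)$. Put
\[
\UU(\Omega):=\{\nabla^{m-1}u:\,Lu=0\text{ in }\Omega\},\qquad
\HH^p:=\{U\in\UU(\Omega):\,\N U\in L^p\}.
\]
Let $\X^p$ be the closure in $L^p$ of $\{(\nabla^{m-1}F)|_{\partial\Omega}:F\in C^\infty_0(\R^n,\C^M)\}$. For $m=1$ this is just $L^p$. The Dirichlet problem, in its dilation invariant form, is
\[
(D_p)\qquad U\in\HH^p,\qquad U\nt=f\in\X^p\ \text{ a.e.}
\]
The Regularity problem $(R_p)$ asks in addition that $\N(\nabla U)\in L^p$. We call $(D_p)$ {\tt well-posed} if each $f\in\X^p$ has a unique solution $U_f$, and $\|\N U_f\|_p\leq C\|f\|_p$. In that case the {\tt Poisson semigroup} is defined by $T(0):=I$ and
\[
(T(t)f)(x):=U_f(x,\varphi(x)+t),\qquad t>0 .
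\]
Its infinitesimal generator is denoted by $\A$. Our starting point is the following theorem of J.\,M.~Martell, D.~Mitrea, I.~Mitrea and M.~Mitrea.

\begin{theorem}[{\cite[Theorems 1.1--1.3]{MMMM}}]\label{T0}
Let $m=1$, let $L$ be strongly elliptic, and let $\Omega=\R^n_+$. Then $(D_p)$ is well-posed, $D(\A)$ is the dense subspace of $L^p_1$ formed by the data for which $(R_p)$ is solvable, and $\A f=(\partial_nU_f)\nt$. If some conormal derivative of $L^\top$ annihilates its canonical fundamental solution on $\partial\R^n_+\setminus\{0\}$, then $D(\A)=L^p_1$.
\end{theorem}

In \cite[Theorem 6.1]{MMMM} the generator is also identified in graph Lipschitz domains, extending Dahlberg's work on the Laplacian \cite{Dah}. Besides well-posedness, that result assumes a Fatou theorem and the comparability of $\N$ and $\mathcal{A}$. These assumptions are verified there for real symmetric strongly elliptic systems with $p$ near $2$. Our first result assumes only what is needed to define the semigroup.

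\begin{theorem}\label{T1}
Let $L$ be weakly elliptic of order $2m$, let $\Omega$ be a graph Lipschitz domain, and suppose that $(D_p)$ is well-posed. Then $\{T(t)\}_{t\geq0}$ is a bounded analytic $C_0$-semigroup on $\X^p$, and the following hold.
\begin{enumerate}
\item[(a)] $D(\A)=\{f\in\X^p\cap L^p_1:\ (R_p)\text{ with datum $f$ is solvable}\}$. For $f\in D(\A)$,
\[
\A f=(\partial_nU_f)\nt,\qquad \|\A f\|_p\approx\|\N(\nabla U_f)\|_p,\qquad
\|\nabla f\|_p\leq C\|\A f\|_p .
\]
\item[(b)] For each $k\geq1$, $D(\A^k)=\{f\in\X^p:\ \N(\nabla^jU_f)\in L^p\text{ for }0\leq j\leq k\}$, and on this space $\A^kf=(\partial_n^kU_f)\nt$.
\item[(c)] If $\Omega=\R^n_+$, then $D(\A^k)=\X^p\cap L^p_k$ for each $k\geq1$.
\end{enumerate}
\end{theorem}

Part (c) removes the conormal condition from Theorem~\ref{T0}. A related condition, the existence of a distinguished coefficient tensor, is still imposed in the recent paper \cite{Ma}, which treats more general function spaces. For $k=m=1$ and accretive coefficients, however, (c) is essentially contained in the work of Auscher and Mourgoglou \cite{AM}. The substance of Theorem~\ref{T1} lies in (a) and (b), where the Lipschitz constant is arbitrary. Part (c) cannot hold in that generality, as the Laplacian in a re-entrant sector shows for large $p$.

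The main ingredient is the next theorem.

\begin{theorem}\label{T2}
Let $\Omega$ be a graph Lipschitz domain. Assume either that $L$ is strongly elliptic, or that $L$ is weakly elliptic and $(D_q)$ is well-posed for some $q\in(1,\infty)$. Then for every $p\in(1,\infty)$ and $U\in\HH^p$ the trace $U\nt$ exists a.e., and
\begin{align}
\|\mathcal{A}(\nabla U)\|_p&\approx\|\N U\|_p,\label{SN}\\
\|\N(\nabla U)\|_p&\leq C\|\N(\partial_nU)\|_p,\label{conj}
\end{align}
with constants independent of $U$.
\end{theorem}

For real symmetric systems \eqref{SN} is due to Dahlberg, Kenig, Pipher and Verchota \cite{DKPV}. Verchota and Vogel \cite{VV} obtained it, together with a Fatou theorem, for nonsymmetric second-order systems in the plane. For accretive second-order systems with transversally independent coefficients, \cite{AM} contains, in certain ranges of $p$, the bound for $\N$ by $\mathcal{A}$ and two-sided estimates at the level of $\nabla u$.

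By Theorem~\ref{T1}, what remains is to find the exponents for which $(D_p)$ is well-posed. Without symmetry even $p=2$ may fail (see \cite{VV}), so consider real symmetric strongly elliptic systems of second order. In bounded Lipschitz domains in $\R^3$ every $p\geq2$ is allowed, by Dahlberg and Kenig \cite{DK}. For $n\geq4$, Shen \cite{Sh} obtained the range $2-\varepsilon<p<\frac{2(n-1)}{n-3}+\varepsilon$. This range was known to be sharp for $\Delta^\ell$ when $4\leq n\leq2\ell+1$; see \cite{MNP}, \cite{PV}, \cite{Sh}. To our knowledge it has been open whether second-order systems allow every $p\geq2$, as the Laplacian does. They do not.

\begin{theorem}\label{T3}
Let $n\geq4$ and $1<p<\infty$. Then $(D_p)$ is well-posed for every real symmetric strongly elliptic second-order system, in every graph Lipschitz domain in $\R^n$, if and only if
\begin{equation}\label{range}
2\leq p\leq\frac{2(n-1)}{n-3}.
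\end{equation}
Moreover, for each $p>\frac{2(n-1)}{n-3}$ there are such a system $L$, a bounded Lipschitz domain $D$, and a Lipschitz function $f$ on $\partial D$, such that no solution of $Lu=0$ in $D$ with nontangential trace $f$ has nontangential maximal function in $L^p(\partial D)$. In particular there is no bounded solution, and the Agmon--Miranda maximum principle fails.

For $n\in\{4,5\}$ and $p>\frac{2(n-1)}{n-3}$, both counterexamples are Lam\'e systems $\mu\Delta+(\lambda+\mu)\nabla\Div$ with $\mu>0$ and $2\mu+\lambda>0$.
\end{theorem}

The new assertions here concern $p>\frac{2(n-1)}{n-3}$. The sufficiency of \eqref{range} is a consequence of Shen's theorem, and the failure for $p<2$ is classical. Our systems depend on $p$. The Lam\'e examples have $(2\mu+\lambda)/\mu$ small, and we make no claim about moduli with $\lambda+\mu>0$.

Section~\ref{S2} gathers tools, among them a conservation law for null-solutions. Theorem~\ref{T2} is proved in \S\ref{S3}, and Theorem~\ref{T1} in \S\ref{S4}. In \S\ref{S5} we prove Theorem~\ref{T3} by transferring conical singularities from $\Delta^\ell$ to second-order systems.

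\section{Analytical tools}\label{S2}

Constants may depend on $L$, $\Omega$, $\kappa$ and $p$. We write $\avg_E$ for the mean over $E$, $B(x,t)$ for balls in $\R^d$, and $\psi_t(x):=t^{-d}\psi(x/t)$ for kernels on $\R^d$. The Hardy--Littlewood maximal operator in the variable $x$ is $\M$. For $F$ defined in $\R^n_+$ set $F^*(x):=\sup_{|y-x|<t}|F(y,t)|$ and
\begin{gather*}
\|F\|_{\sV_p}:=\Big\|\Big(\int_0^\infty|F(\cdot,t)|^2\frac{dt}t\Big)^{1/2}\Big\|_p,\qquad
\|F\|_{\sT_p}:=\Big\|\Big(\iint_{|y-\cdot|<t}|F|^2\frac{dy\,dt}{t^n}\Big)^{1/2}\Big\|_p,\\
\|F\|_{\mathsf{C}}^2:=\sup_{x,r}\ r^{-d}\int_0^r\!\int_{B(x,r)}|F|^2\frac{dy\,dt}t .
\end{gather*}
Changing the aperture of the cones in $\|F^*\|_p$ or $\|F\|_{\sT_p}$ gives an equivalent norm. We use the following standard estimates, in which $\psi$ is a Schwartz function with $\int\psi=0$; see \cite{St93}, \cite{CMS}, and \cite{CV} for \eqref{Carl}:
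\begin{gather}
\|\M F\|_{\sV_p}\leq C\|F\|_{\sV_p},\qquad
\iint|FG|\frac{dx\,dt}t\leq C\|F\|_{\sT_p}\|G\|_{\sT_{p'}},\label{FS}\\
\|FG\|_{\sT_p}\leq C\|F\|_{\mathsf{C}}\|G^*\|_p,\label{Carl}\\
\|\psi_t*g\|_{\sT_p}\leq C\|g\|_p,\qquad\|\psi_t*g\|_{\mathsf{C}}\leq C\|g\|_\infty .\label{LP}
\end{gather}
We also use Hardy's inequality: if $k\geq1$ and $z(s)\to0$ as $s\to\infty$, then
\begin{equation}\label{Hardy}
\int_0^\infty|z|^2s^{2k-1}\,ds\leq\int_0^\infty|z'|^2s^{2k+1}\,ds .
\end{equation}

Null-solutions of a weakly elliptic system obey interior estimates \cite[Theorem 11.9]{DM}: $r^k|\nabla^kU(X)|$ is at most $C_k$ times the mean of $|U|$ over the ball of radius $r$ about $X$. For a function $U$ in $\Omega$ and $\sigma>0$ write $U_\sigma:=U(\cdot+\sigma\mathbf{e}_n)$, and put
\[
\bN(U):=\|\N U\|_p,\qquad
\bS(U):=\Big\|\Big(\int_0^\infty|\nabla U(\cdot,\varphi(\cdot)+s)|^2s\,ds\Big)^{1/2}\Big\|_p .
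\]
Then $\bS(U_\sigma)\leq\bS(U)$, and $\N U_\sigma$ increases to $\N U$ as $\sigma\to0$. If $LU=0$, interior estimates give, for $k\geq0$,
\begin{equation}\label{decay}
\begin{gathered}
\N(\nabla^kU_\sigma)\leq C_k\sigma^{-k}\N U,\\
|\nabla^kU(x,\varphi(x)+s)|\leq C_ks^{-k}\min\{\N U(x),\,s^{-d/p}\bN(U)\}.
\end{gathered}
\end{equation}
The bounded domains
\begin{equation}\label{OmR}
\Omega_R:=\{|x|<R,\ \varphi(x)<x_n<\varphi(0)+10(1+\Lambda)R\}
\end{equation}
have, after rescaling by $R$, a Lipschitz character independent of $R$.

\begin{lemma}\label{Ltrace}
If $U\in\HH^p$ and $\sigma>0$, then $U_\sigma|_{\partial\Omega}\in\X^p$.
\end{lemma}

\begin{proof}
Only $m\geq2$ needs proof. Let $U=\nabla^{m-1}u$. We have $\|U_\sigma\|_{L^p(\Omega_R)}\leq CR^{1/p}\bN(U)$. By the Poincar\'e and trace inequalities in $\Omega_R$, there is a polynomial $Q_R$ of degree at most $m-2$ with
\[
\|\nabla^k(u_\sigma-Q_R)\|_{L^p(\partial\Omega\cap\{|x|<R\})}\leq CR^{m-1-k}\bN(U),\qquad 0\leq k\leq m-1 .
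\]
Take $\chi\in C^\infty_0(B(0,1))$ equal to $1$ near $0$. The traces of $\nabla^{m-1}[\chi(x/R)(u_\sigma-Q_R)]$ belong to $\X^p$ and are bounded in $L^p$. They converge pointwise, hence weakly, to $U_\sigma|_{\partial\Omega}$. Since $\X^p$ is weakly closed, the lemma follows.
\end{proof}

We flatten $\Omega$ by the Dahlberg--Kenig--Ne\v{c}as--Stein change of variables. Fix an even $\eta\in C^\infty_0(B(0,1))$ with $\int\eta=1$, and let
\[
\rho(x,t):=ct+(\eta_t*\varphi)(x),\qquad w^\sharp(x,t):=w(x,\rho(x,t)),\qquad\beta:=t|\nabla^2\rho|,
\]
where $c=c(\eta,\Lambda)$ is so large that $1\leq\partial_t\rho\leq2c$. The map $(x,t)\mapsto(x,\rho(x,t))$ is bi-Lipschitz from $\R^n_+$ onto $\Omega$, and the preimage of $\Gamma(x)$ lies in a cone $\{|y-x|<C_0t\}$ with $C_0\geq1$. We have $\beta+t|\nabla\beta|\leq C$, and $\|\beta\|_{\mathsf{C}}\leq C$ by \eqref{LP} applied to $\nabla\varphi$. For a null-solution $U$ of $L$ define
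\[
a=a_U:=\sum_{k=1}^{2m}t^k|(\nabla^kU)^\sharp|,\qquad\bar a(x,t):=\sup_{|y-x|<t}a(y,t).
\]
With $I(x,t):=B(x,2t)\times(t/2,2t)$, interior estimates yield
\begin{equation}\label{int}
\bar a(x,t)\leq Ct\avg_{I(x,t)}|(\nabla U)^\sharp|,\qquad
\bar a(x,t)\leq C\avg_{I(x,t)}|U^\sharp| .
\end{equation}
Clearly $\|a\|_{\sT_p}+\|a\|_{\sV_p}\leq C\|\bar a\|_{\sV_p}$. The first bound in \eqref{int} controls $\|\bar a\|_{\sV_p}$ by the $\sV_p$ norm of $t(\nabla U)^\sharp$, using \eqref{FS}, and also by its $\sT_p$ norm, using Jensen's inequality. Interior estimates inside $\Gamma(x)$ give $\bS(U)\leq C\|\mathcal{A}(\nabla U)\|_p$. The second bound in \eqref{int} gives $\bar a^*\leq C\M(\N U)$. Hence
\begin{equation}\label{equiv}
\bS(U)\approx\|a\|_{\sV_p}\approx\|a\|_{\sT_p}\approx\|\mathcal{A}(\nabla U)\|_p,\qquad
\|\bar a^*\|_p\leq C\bN(U).
\end{equation}

\begin{lemma}\label{Lcons}
Let $LU=0$ in $\Omega$, and set $Z:=\sum_{k=0}^{2m-1}\frac{(-t\partial_t\rho)^k}{k!}(\partial_n^kU)^\sharp$. Then
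\begin{equation}\label{cons}
\partial_tZ+\Div_xW=H,\qquad|Z-U^\sharp|+|W|\leq Ca,\qquad|H|\leq C\beta a/t .
\end{equation}
Here $W$ is linear in $t^{2m-1}(\nabla^{2m-1}U)^\sharp$, with coefficients which are fixed smooth functions of $\nabla\rho$. Moreover,
\begin{equation}\label{h}
h(x):=\iint_{|y-x|<t}|H(y,t)|\frac{dy\,dt}{t^d}\quad\text{satisfies}\quad\|h\|_p\leq C\bS(U).
\end{equation}
\end{lemma}

\begin{proof}
Since $\partial_tw^\sharp=(\partial_t\rho)(\partial_nw)^\sharp$, the sum for $\partial_tZ$ telescopes:
\[
\partial_tZ=\frac{(-t\partial_t\rho)^{2m-1}}{(2m-1)!}(\partial_t\rho)(\partial_n^{2m}U)^\sharp+O(\beta a/t).
\]
For $v\in\R^d$ we may write $L(\zeta)=L(-v,1)\zeta_n^{2m}+\sum_{j\leq d}(\zeta_j+v_j\zeta_n)L_j(v;\zeta)$, where $L_j$ is a polynomial, homogeneous of degree $2m-1$ in $\zeta$. The matrix $L(-v,1)$ is invertible. Take $v=\nabla_x\rho$ and use $\partial_jw^\sharp=(\partial_jw)^\sharp+(\partial_j\rho)(\partial_nw)^\sharp$. The equation $LU=0$ becomes
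\[
(\partial_n^{2m}U)^\sharp=\sum_{j\leq d}\ \sum_{|\alpha|=2m-1}c_{j\alpha}(\nabla_x\rho)\,\partial_j\big[(\partial^\alpha U)^\sharp\big]
\]
with smooth matrices $c_{j\alpha}$. Insert this above and move $\partial_j$ in front of the coefficients. The error is again $O(\beta a/t)$, which proves \eqref{cons}. Finally, for $0\leq w\in L^{p'}$, \eqref{FS} and \eqref{Carl} give
\[
\int hw\,dx\leq C\iint a\,\beta\,\Big(\avg_{B(y,t)}w\Big)\frac{dy\,dt}t\leq C\|a\|_{\sT_p}\|\M w\|_{p'} .\qedhere
\]
\end{proof}

\section{Square function estimates in Lipschitz domains}\label{S3}

The first two lemmas use weak ellipticity only.

\begin{lemma}\label{LNS}
If $LU=0$ in $\Omega$ and $\N U_\sigma\in L^p$ for every $\sigma>0$, then $\bN(U)\leq C\bS(U)$.
\end{lemma}

\begin{proof}
Replacing $U$ by $U_\sigma$, we may assume that $U$ is smooth near $\overline\Omega$ and $\N U\in L^p$. Let $f:=U|_{\partial\Omega}$. For $g\in C^\infty_0(\R^d)$ put $G:=\eta_t*g$. Then $\partial_tG=-\Div(\psi_t*g)$, where $\psi(x):=x\eta(x)$ has integral zero. By \eqref{cons},
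\[
\frac d{dt}\int ZG\,dx=\int\Big(W\cdot\nabla_xG+HG+(Z-U^\sharp)\partial_tG+\nabla_xU^\sharp\cdot(\psi_t*g)\Big)dx .
\]
The integral $\int ZG\,dx$ tends to $\int fg\,dx$ as $t\to0$. By \eqref{decay} it tends to $0$ as $t\to\infty$. So \eqref{FS}, \eqref{LP} and \eqref{h} imply
\[
\Big|\int fg\,dx\Big|\leq C\iint a\,\big(t|\nabla G|+|\psi_t*g|\big)\frac{dx\,dt}t+C\int hG^*dx\leq C\bS(U)\|g\|_{p'} .
\]
Thus $\|f\|_p\leq C\bS(U)$.

Let $h_1(x):=(\int_0^\infty\M a(x,s)^2\,ds/s)^{1/2}$, so that $\|h_1\|_p\leq C\bS(U)$. By \eqref{cons},
\[
|\eta_t*Z(\cdot,t)|=\Big|\eta_t*f+\int_0^t\eta_t*(H-\Div W)(\cdot,s)\,ds\Big|\leq C(\M f+\M h+h_1).
\]
If $|y-x|<C_0t$, then $U^\sharp(y,t)$ differs from $(\eta_t*Z(\cdot,t))(x)$ by at most $C\sup_{|z-x|<C_0t}a(z,t)$. By \eqref{int} this is at most $Ch_1(x)$. Hence $\N U\leq C(\M f+\M h+h_1)$.
\end{proof}

For the converse we first estimate the square function of a regularized trace of $U$. Let $P_t:=e^{t^2\Delta_x/2}$, so that $\partial_tP_t=t\Delta_xP_t$. For $U\in\HH^p$ define
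\begin{equation}\label{Y}
Y(\cdot,t):=P_tZ(\cdot,t)+\int_0^t\Div P_tW(\cdot,s)\,ds .
\end{equation}
By \eqref{decay}, $|Z|+|W|+t|H|\leq C\N U(x)$ at each point $(x,t)$. So $Y$ is well defined, and \eqref{cons} gives
\begin{equation}\label{heat}
(\partial_t-t\Delta_x)Y=P_tH(\cdot,t),\qquad t^k|\nabla_x^kY|\leq C_kP_{2t}(\N U),\qquad\|Y^*\|_p\leq C\bN(U).
\end{equation}
The next proof adapts Stein's use of $\Delta|u|^q$ in \cite[Chapter IV]{St70}.

\begin{lemma}\label{Lheat}
If $U\in\HH^p$, then $\|t\nabla_xY\|_{\sT_p}^2\leq C\bN(U)\big(\bN(U)+\bS(U)\big)$.
\end{lemma}

\begin{proof}
Write $\bN,\bS$ for $\bN(U),\bS(U)$. Fix $0<t_0<t_1$, and restrict all integrals in $t$ to $(t_0,t_1)$. Let $\Theta$ be the corresponding truncation of $\|t\nabla_xY\|_{\sT_p}$, which is finite by \eqref{heat}. Fix $1<q<\min\{p,2\}$ and let $r:=(p/q)'$. Take $0\leq w\in C^\infty_0(\R^d)$ with $\|w\|_r=1$, and put $\omega:=P_tw$.

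For $\delta>0$ let $\Psi:=(|Y|^2+\delta^2)^{q/2}-\delta^q$. Then $0\leq\Psi\leq|Y|^q$, $|\nabla_x\Psi|\leq q|Y|^{q-1}|\nabla_xY|$, and
\[
(t\Delta_x-\partial_t)\Psi\geq q(q-1)\,t\,(|Y|^2+\delta^2)^{\frac q2-1}|\nabla_xY|^2-q|Y|^{q-1}P_t|H| .
\]
On the strip, $\Psi$ is bounded together with the derivatives that occur here, and $\omega$ decays rapidly. Integrating by parts and using $\partial_t\omega=t\Delta_x\omega$, we get
\[
\iint\omega\,(t\Delta_x-\partial_t)\Psi\leq\int(\omega\Psi)(x,t_0)\,dx-2\iint t\,\nabla_x\omega\cdot\nabla_x\Psi .
\]
Letting $\delta\to0$ gives, with a constant $c_q>0$,
\begin{multline*}
c_q\iint t\omega|Y|^{q-2}|\nabla_xY|^2\leq\int(Y^*)^q\M w\\
+\iint t|Y|^{q-1}|\nabla_xY||\nabla_x\omega|+\iint|H|\,P_t(|Y|^{q-1}\omega).
\end{multline*}
Note that $\frac{q-1}p+\frac1p+\frac1r=1$. The first term on the right is at most $C\bN^q$. For the second, write it as an integral over cones and use H\"older's inequality and \eqref{LP}. It is at most $C\bN^{q-1}\Theta\|t\nabla_x\omega\|_{\sT_r}\leq C\bN^{q-1}\Theta$. The third is at most $C\int h\,\M\big((Y^*)^{q-1}\M w\big)\leq C\bN^{q-1}\bS$.

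Since $\avg_{B(y,t)}w\leq C\omega(y,t)$, the left side controls $\int Jw\,dx$, where
\[
J(x):=\iint_{|y-x|<t}|Y|^{q-2}|t\nabla_xY|^2\frac{dy\,dt}{t^n}.
\]
By duality $\|J\|_{p/q}\leq C\bN^{q-1}(\bN+\Theta+\bS)$. Therefore
\[
\Theta^2\leq\|(Y^*)^{2-q}J\|_{p/2}\leq C\bN(\bN+\Theta+\bS).
\]
Absorb $\Theta$, and let $t_0\to0$ and $t_1\to\infty$.
\end{proof}

It remains to recover $\nabla U$ from $\nabla_xY$. We do so only at the scales where $\partial\Omega$ is nearly flat. The other scales satisfy a Carleson packing condition. This division is familiar from the theory of uniform rectifiability; compare \cite{HMM}.

Call $v\in\R^d$ a {\tt limiting slope} if there are $x_j\in\R^d$ and $t_j>0$ such that
\begin{equation}\label{phij}
\varphi_j(y):=\frac{\varphi(x_j+t_jy)-\varphi(x_j)}{t_j}\longrightarrow v\cdot y\quad\text{locally uniformly.}
\end{equation}
The injectivity half of the Lopatinskii--Shapiro condition holds at these slopes.

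\begin{lemma}\label{LLop}
Under the hypotheses of Theorem~\ref{T2}, let $v$ be a limiting slope, $s:=x_n-v\cdot x$, and $\xi\in\R^d\setminus\{0\}$. Suppose that $u=e^{i\xi\cdot x}z(s)$ solves $Lu=0$ in $\R^n$, that $z$ is bounded on $(0,\infty)$, and that $z^{(k)}(0)=0$ for $0\leq k\leq m-1$. Then $z=0$.
\end{lemma}

\begin{proof}
By weak ellipticity, the differential equation for $z$ has no purely imaginary characteristic root. So $z$ and its derivatives decay exponentially at $+\infty$.

Suppose first that $L$ is strongly elliptic. The function $z_+:=z\mathbf{1}_{(0,\infty)}$ belongs to $H^m(\R)$. Pairing the equation with $z_+$ and using Plancherel's theorem gives $\int\langle L(\xi-\tau v,\tau)\widehat{z_+},\widehat{z_+}\rangle\,d\tau=0$. Hence $z=0$.

Suppose now that $(D_q)$ is well-posed. If $U\in\HH^q$ is continuous on $\overline\Omega$, its trace lies in $\X^q$, by Lemma~\ref{Ltrace} and dominated convergence. Thus
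\begin{equation}\label{apriori}
\|U_t|_{\partial\Omega}\|_q\leq C_1\|U|_{\partial\Omega}\|_q,\qquad t>0 .
\end{equation}
By scaling, this holds with the same $C_1$ in the domains $\Omega^j:=\{x_n>\varphi_j(x)\}$.

Choose a nonzero $\chi\in C^\infty_0(B(0,1))$, and a smooth $\zeta$ with $\zeta(s)=1$ for $s\geq-1$ and $\zeta(s)=0$ for $s\leq-2$. For $R\geq1$ let $u^R:=\chi(x/R)u$ and $F^R:=\zeta(s)Lu^R$. Then $F^R$ is a Schwartz function, and $\|F^R\|_{W^{k,q}(\R^n)}\leq C_kR^{d/q-1}$ for all $k$. The operator
\[
\mathfrak{D}:=(i|\xi|^2)^{-1}\sum_{j\leq d}\xi_j(\partial_j+v_j\partial_n)
\]
satisfies $\mathfrak{D}s=0$ and $\mathfrak{D}u=u$. Let $\mathcal{T}$ be the Fourier multiplier $\mathfrak{D}^{2m}L^{-1}$. Its symbol is smooth off the origin and homogeneous of degree $0$. Put
\[
w^R:=\zeta(s)\mathfrak{D}^{2m}u^R-\mathcal{T}F^R .
\]
This function is smooth, and it is $O(|X|^{-n})$ at infinity together with its derivatives. Also, $Lw^R=[L,\zeta]\mathfrak{D}^{2m}u^R$ is supported in $\{|x|\leq R,\ -2\leq s\leq-1\}$. This set misses $\overline{\Omega^j}$ for large $j$. Apply \eqref{apriori} in $\Omega^j$ and let $j\to\infty$:
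\[
\|\nabla^{m-1}w^R\|_{L^q(\{s=t\})}\leq C_1\|\nabla^{m-1}w^R\|_{L^q(\{s=0\})}.
\]
By Mikhlin's theorem and the trace theorem, for each $t\geq0$ the difference $\nabla^{m-1}w^R-\chi(x/R)\nabla^{m-1}u$ has norm $O(R^{d/q-1})$ in $L^q(\{s=t\})$. The function $|\nabla^{m-1}u|$ depends only on $s$ and vanishes at $s=0$. Dividing by $R^{d/q}$ and letting $R\to\infty$, we find that it vanishes for all $s>0$. So $u=\mathfrak{D}^{m-1}u=0$.
\end{proof}

For $R\geq1$ let $E_R$ be the set of points $(x,t)$ such that $\beta(y,s)>1/R$ for some $(y,s)$ with $|y-x|\leq Rt$ and $t/R\leq s\leq Rt$. Since $t|\nabla\beta|\leq C$,
\[
\mathbf{1}_{E_R}(x,t)\leq C_R\,t^{-n}\int_{t/(2R)}^{2Rt}\int_{B(x,2Rt)}\beta^2\,dy\,ds .
\]
Fubini's theorem then gives $\|\mathbf{1}_{E_R}\|_{\mathsf{C}}\leq C_R$. If $(x,t)\in E_R$ and $|y-x|<t$, then $(y,t)\in E_{R+1}$. So, by \eqref{Carl} and \eqref{equiv},
\begin{equation}\label{bad}
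\|a\mathbf{1}_{E_R}\|_{\sV_p}\leq C\|\bar a\mathbf{1}_{E_{R+1}}\|_{\sT_p}\leq C_R\bN(U).
\end{equation}
To treat the remaining points, define
\[
b(x,t):=\avg_{B(x,t)}t|\nabla_xY(\cdot,t)|,\qquad
\mathcal{K}a(x,t):=\int_0^\infty\min\Big\{\frac st,\frac ts\Big\}^{1/2}\M a(x,s)\frac{ds}s .
\]

\begin{lemma}\label{Lflat}
Under the hypotheses of Theorem~\ref{T2}, for each $\varepsilon>0$ there is $R\geq1$ such that
\[
a\leq Rb+\varepsilon\mathcal{K}a\quad\text{in }\R^n_+\setminus E_R,\quad\text{for all }U\in\HH^p .
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails for $R=j$, for a function $U^j$, at a point $(x_j,t_j)\notin E_j$, where $j=1,2,\dots$ All quantities involved are invariant under translations and dilations. So we may replace $\varphi$ by the function $\varphi_j$ in \eqref{phij}, move the point to $(0,1)$, and normalize so that
\begin{equation}\label{norm}
a_j(0,1)=1,\qquad b_j(0,1)\leq1/j,\qquad\mathcal{K}a_j(0,1)\leq1/\varepsilon .
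\end{equation}

\emph{Step 1: passage to a half-space.} Along a subsequence, $\varphi_j$ converges locally uniformly. Then $\rho_j$ converges with all derivatives on compact subsets of $\R^n_+$. Since $\beta_j\to0$ on such sets, the limit is $\rho=ct+v\cdot x$, and $v$ is a limiting slope. By \eqref{int} and \eqref{norm},
\begin{equation}\label{growth}
a_j(x,t)\leq C_\varepsilon\max\{t,1/t\}^{1/2}(1+|x|/t)^d,\qquad
\int_0^\sigma\M a_j(0,t)\,dt\leq\sigma^{1/2}/\varepsilon
\end{equation}
for $\sigma\leq1$. Subtract from $U^j$ the constant $(U^j)^\sharp(0,1)$. This changes neither $a_j$ nor $\nabla_xY_j$. A further subsequence of $U^j$ then converges, locally with all derivatives, to some $U=\nabla^{m-1}u$ with $Lu=0$ in $\{x_n>v\cdot x\}$. Let $a,Z,W,Y$ correspond to this $U$ and to the limit $\rho$. Then $a(0,1)=1$, and $a$ satisfies \eqref{growth} by Fatou's lemma.

\emph{Step 2: the limit has constant trace.} On $B(0,1)\times\{1\}$, the part $s<\sigma$ of the integral in \eqref{Y} contributes at most $C\sigma^{1/2}/\varepsilon$ to $\nabla_xY_j$, uniformly in $j$. The same holds for $\nabla_xY$. Dominated convergence applies to the rest of \eqref{Y}, by the first bound in \eqref{growth}. So \eqref{norm} gives $\nabla_xY(\cdot,1)=0$ in $B(0,1)$.

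In the limit $H=0$. Hence the tempered distribution $F:=Z(\cdot,t)+\Div\int_0^tW(\cdot,s)\,ds$ does not depend on $t$. The function $P_1\nabla F=\nabla_xY(\cdot,1)$ is real-analytic, so it vanishes identically, and $F$ is constant. By the second bound in \eqref{growth}, $Z(\cdot,t)\to F$ as tempered distributions when $t\to0$.

\emph{Step 3: the limit is constant.} Use the coordinates $(x,s)$, where $s=x_n-v\cdot x=ct$. By \eqref{growth}, $u$ and its derivatives grow at most polynomially in $\{s\geq s_0\}$, for each $s_0>0$. Let $\widehat u$ be the Fourier transform in $x$, and put $\mathbf{z}:=(\widehat u,\dots,\partial_s^{2m-1}\widehat u)$. The equation reads $\partial_s\mathbf{z}=Q(\xi)\mathbf{z}$, where $Q$ is a polynomial matrix with no purely imaginary eigenvalue for $\xi\neq0$. Thus $\mathbf{z}(s)=e^{sQ}\mathbf{z}_0$ for a distribution $\mathbf{z}_0$. In particular $\widehat u$ is smooth up to $s=0$ as a distribution-valued function of $s$.

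It follows that $\widehat Z(\cdot,t)$ and $\widehat{U^\sharp}(\cdot,t)$ have the same limit as $t\to0$. By Step 2 this limit is supported at $\xi=0$. So $\xi^\alpha\partial_s^k\widehat u(\cdot,0)$ vanishes off the origin whenever $|\alpha|+k=m-1$. In other words, $\pi\mathbf{z}_0=0$ off the origin, where $\pi$ selects the first $m$ blocks.

Let $\Pi_+(\xi)$ be the spectral projection of $Q(\xi)$ for the right half-plane. It is smooth for $\xi\neq0$, and $\Pi_+\mathbf{z}_0=e^{-sQ}\Pi_+\mathbf{z}(s)$. As $s\to\infty$, the matrix $e^{-sQ}\Pi_+$ decays exponentially with all $\xi$-derivatives on compact subsets of $\{\xi\neq0\}$, while $\mathbf{z}(s)$ grows polynomially. Hence $\Pi_+\mathbf{z}_0=0$ off the origin. By Lemma~\ref{LLop} the linear map $(\pi,\Pi_+(\xi))$ is injective for $\xi\ne0$, so it has a smooth left inverse. Therefore $\mathbf{z}_0$ is supported at the origin.

Consequently $u$ is a polynomial in $x$, of degree bounded independently of $s$. By the equation, each application of $\partial_s^{2m}$ lowers this degree. So $u$ is a polynomial in $(x,s)$. By \eqref{growth}, $(\nabla U)^\sharp=O(t^{-1/2})$ in the cone $|x|<t$ as $t\to\infty$. Thus $\nabla U=0$, which contradicts $a(0,1)=1$.
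\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Jensen's inequality gives $\|b\|_{\sV_p}\leq C\|t\nabla_xY\|_{\sT_p}$. Young's inequality and \eqref{FS} give $\|\mathcal{K}a\|_{\sV_p}\leq C\bS(U)$. Combining \eqref{bad} with Lemmas~\ref{Lheat} and~\ref{Lflat}, we obtain
\[
\bS(U)\leq C\varepsilon\bS(U)+C_\varepsilon\bN(U)+C_\varepsilon\bN(U)^{1/2}\bS(U)^{1/2},\qquad U\in\HH^p,
\]
with $C$ independent of $\varepsilon$. Thus $\bS(U)\leq C\bN(U)$ whenever $\bS(U)<\infty$. For general $U\in\HH^p$ and $0<\sigma<\tau$, \eqref{decay} shows that
\[
|\nabla(U_\sigma-U_\tau)(x,\varphi(x)+s)|\leq C\min\{\sigma^{-1},\tau s^{-2}\}\N U(x).
\]
So $\bS(U_\sigma-U_\tau)$ is finite, and hence at most $C\bN(U)$. Let $\sigma\to0$ and $\tau\to\infty$, and use Fatou's lemma. Together with Lemma~\ref{LNS} and \eqref{equiv}, this proves \eqref{SN}.

The translations $z\mapsto z(\cdot+\sigma)$ are strongly continuous contractions of $L^2(\R_+,s\,ds)$. By dominated convergence, $\bS(U-U_\sigma)\to0$ as $\sigma\to0$. Hence $\bN(U-U_\sigma)\to0$. Since $U_\sigma$ is continuous on $\overline\Omega$, the nontangential oscillation of $U$ at $x$ is at most $2\N(U-U_\sigma)(x)$. So $U\nt$ exists a.e.

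Finally, suppose $\N(\partial_nU)\in L^p$. By \eqref{decay}, Lemma~\ref{LNS} applies to $\nabla U$. Using \eqref{Hardy} for $\nabla^2U$ on vertical lines, then \eqref{equiv} and \eqref{SN}, we get
\[
\bN(\nabla U)\leq C\bS(\nabla U)\leq C\|a_{\partial_nU}\|_{\sV_p}\leq C\bN(\partial_nU).\qedhere
\]
\end{proof}

\section{The infinitesimal generator and its iterations}\label{S4}

With Theorem~\ref{T2} available, parts (a) and (b) follow the scheme of \cite{MMMM}.

\begin{proof}[Proof of Theorem~\ref{T1}]
By Lemma~\ref{Ltrace}, $T(t)$ maps $\X^p$ into itself, and $|T(t)f|\leq\N U_f$. Uniqueness gives $U_{T(t)f}=(U_f)_t$, which is the semigroup law. Strong continuity follows by dominated convergence. By \eqref{decay}, the map $t\mapsto T(t)f$ is differentiable in $L^p$ for $t>0$, with
\begin{equation}\label{der}
\frac d{dt}T(t)f=(\partial_nU_f)_t\big|_{\partial\Omega},\qquad\Big\|\frac d{dt}T(t)f\Big\|_p\leq\frac Ct\|f\|_p .
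\end{equation}
So the semigroup is bounded and analytic.

(a) Let $f\in D(\A)$. Then $\frac d{dt}T(t)f=T(t)\A f$, so \eqref{der} gives
\begin{equation}\label{UA}
\partial_nU_f=U_{\A f}.
\end{equation}
Hence $\A f=(\partial_nU_f)\nt$, and \eqref{conj} yields $\|\A f\|_p\leq\|\N(\nabla U_f)\|_p\leq C\|\A f\|_p$. Since $|\nabla_xT(t)f|\leq C\N(\nabla U_f)$ and $T(t)f\to f$ in $L^p$, we have $f\in L^p_1$ and $\|\nabla f\|_p\leq C\|\A f\|_p$.

Conversely, suppose that $(R_p)$ is solvable with datum $f$. The solution must be $U_f$, so $\partial_nU_f\in\HH^p$. By Theorem~\ref{T2} this function has a nontangential trace $g$. The quotients $(T(t)f-f)/t$ are means of $\partial_nU_f$ over vertical segments. They converge to $g$ a.e.\ and are dominated by $\N(\partial_nU_f)$. Thus $f\in D(\A)$.

(b) We argue by induction on $k$; the case $k=1$ was just proved. Let $f\in D(\A^k)$. Then $f,\A f\in D(\A^{k-1})$. By \eqref{UA}, both $\partial^\alpha U_f$ and $\partial_n\partial^\alpha U_f$ lie in $\HH^p$ when $|\alpha|=k-1$. Now \eqref{conj} gives $\N(\nabla^kU_f)\in L^p$. Conversely, if $\N(\nabla^jU_f)\in L^p$ for $j\leq k$, then $f\in D(\A)$, and $\A f\in D(\A^{k-1})$ by \eqref{UA} and the induction hypothesis. The formula for $\A^k$ follows by iterating \eqref{UA}.

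(c) Let $\varphi=0$, $f\in\X^p\cap L^p_1$, and $U:=U_f$. Horizontal translations preserve $\X^p$ and commute with $f\mapsto U_f$. Taking difference quotients, we find that $\partial_jf\in\X^p$ and $\partial_jU=U_{\partial_jf}$ for $j\leq d$. The equation gives $|\partial_n^{2m}U|\leq C\sum_{j\leq d}|\nabla^{2m-1}\partial_jU|$. Apply Lemma~\ref{LNS}, and then apply \eqref{Hardy} to $\partial_n^2U$ a total of $2m-2$ times. This yields
\[
\bN(\partial_nU)\leq C\bS(\partial_nU)\leq C\sum_{j\leq d}\|a_{\partial_jU}\|_{\sV_p}\leq C\|\nabla f\|_p .
\]
So $f\in D(\A)$ and $\|\A f\|_p\leq C\|\nabla f\|_p$. Since $\A$ commutes with translations, it maps $\X^p\cap L^p_k$ into $\X^p\cap L^p_{k-1}$. Hence $\X^p\cap L^p_k\subset D(\A^k)$. Conversely, if $f\in D(\A^k)$, then by (b) the functions $T(t)f$ are bounded in $L^p_k$, so $f\in L^p_k$.
\end{proof}

\section{The range of exponents for second-order systems}\label{S5}

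Let $n\geq4$ and $\ell:=\lfloor n/2\rfloor\geq2$. Let $\BB$ be the unit ball of $\R^n$, and set
\[
\mathcal{C}_j:=\{x_n>-j|x|\},\qquad D_j:=\mathcal{C}_j\cap\BB,\qquad\mathcal{D}w:=w(\cdot/2).
\]
The cones $\mathcal{C}_j$ increase to the complement of the half-line $\Sigma:=\{x=0,\ x_n\leq0\}$. We shall find singular solutions as eigenvectors of $\mathcal{D}$, using the following standard fact \cite[Chapter IV, \S3]{Ka}:
\begin{equation}\label{pert}
\parbox{10.8cm}{If compact operators $G_j$ on a complex Hilbert space converge in norm to $G$, then each neighborhood of a nonzero eigenvalue of $G$ contains an eigenvalue of $G_j$ for all large $j$.}
\end{equation}
The first lemma is a version of the known singularities of polyharmonic functions outside a slender cone \cite{MNP}, \cite{PV}. We include a proof of the form that we need.

\begin{lemma}\label{Lpoly}
Let $\sigma_0:=\ell-\frac{n-1}2$ and $\varepsilon>0$. For large $j$ there is a nonzero $w\in H^\ell(\BB)$, vanishing outside $D_j$, such that $\Delta^\ell w=0$ in $D_j$ and $\mathcal{D}w=\theta w$, where $|\theta-2^{-\sigma_0}|<\varepsilon$.
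\end{lemma}

\begin{proof}
Equip $H^\ell(\BB)$ with the equivalent inner product
\[
(w,z):=\int_\BB\langle\nabla^\ell w,\nabla^\ell z\rangle+\sum_{i<\ell}\int_{\partial\BB}\langle\nabla^iw,\nabla^iz\rangle .
\]
Let $\mathcal{W}_j$ be the subspace of functions vanishing outside $D_j$. Let $\Pi_j$ be the orthogonal projection onto $\mathcal{W}_j\ominus H^\ell_0(D_j)=\{w\in\mathcal{W}_j:\Delta^\ell w=0\text{ in }D_j\}$. Both $\mathcal{W}_j$ and $H^\ell_0(D_j)$ increase with $j$. So $\Pi_j$ converges strongly to the orthogonal projection $\Pi$ onto $\overline{\bigcup\mathcal{W}_j}\ominus\overline{\bigcup H^\ell_0(D_j)}$.

Take $0\leq\zeta\in C^\infty_0(\BB)$ with $\zeta=1$ on $\frac12\BB$. If $w=\Pi_jw$, then $\zeta w\in H^\ell_0(D_j)$, so $(w,\zeta w)=0$. This gives
\begin{equation}\label{Cacc}
\|\mathcal{D}w\|_{H^\ell}^2\leq C\|w\|_{H^\ell}\|w\|_{H^{\ell-1}},
\end{equation}
uniformly in $j$, and hence also on the range of $\Pi$. By Rellich's theorem, $\mathcal{D}\Pi_j$ and $\mathcal{D}\Pi$ are compact.

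Suppose that $w_j\rightharpoonup w$ along some subsequence. The $\Pi_j$ are self-adjoint and converge strongly, so $\Pi_j(w_j-w)\rightharpoonup0$. By \eqref{Cacc}, $\mathcal{D}\Pi_j(w_j-w)\to0$ in norm. Also $\mathcal{D}\Pi(w_j-w)\to0$ and $\mathcal{D}(\Pi_j-\Pi)w\to0$. Hence $(\mathcal{D}\Pi_j-\mathcal{D}\Pi)w_j\to0$. This proves that $\mathcal{D}\Pi_j\to\mathcal{D}\Pi$ in operator norm.

Next we exhibit a function $w_0$ in the range of $\Pi$ which is homogeneous of degree $\sigma_0$. It suffices that $\Delta^\ell w_0=0$ off $\Sigma$, and that $w_0$ be a limit in $H^\ell(\BB)$ of functions vanishing near $\Sigma$.

If $n=2\ell+1$, take $w_0:=1$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Since $x\in\R^{2\ell}$, the functions $\chi(\log|x|/\log r)$ tend to $1$ in $H^\ell(\BB)$ as $r\to0$.

If $n=2\ell$, take
\[
w_0(X):=(|X|+x_n)^{1/2}=\frac1{\pi\sqrt2}\int_0^\infty\log\Big(\frac{|X+s\mathbf{e}_n|}s\Big)\frac{ds}{\sqrt s}.
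\]
The identity is the real part of $\int_0^\infty\log(1+z/s)s^{-1/2}ds=2\pi\sqrt z$ at $z=x_n+i|x|$. Since $\Delta^\ell\log|X|=0$ in $\R^{2\ell}\setminus\{0\}$, we have $\Delta^\ell w_0=0$ off $\Sigma$. Let $\delta$ be a regularized distance to $\Sigma$. Near $\Sigma\setminus\{0\}$ we can write $w_0=|x|(|X|-x_n)^{-1/2}$. By homogeneity it follows that, for $0\le i\leq\ell$,
\[
\delta^{i-\ell}|\nabla^iw_0|\leq C|X|^{-1/2}\delta^{1-\ell}.
\]
The right side is in $L^2(\BB)$, because its square is homogeneous of degree $1-n$ and $\Sigma$ has codimension $2\ell-1$. So $(1-\chi(\delta/r))w_0\to w_0$ in $H^\ell(\BB)$ as $r\to0$.

In both cases $\mathcal{D}\Pi w_0=2^{-\sigma_0}w_0$. By \eqref{pert}, for large $j$ there is $w\neq0$ with $\mathcal{D}\Pi_jw=\theta w$, where $\theta\neq0$ is as close to $2^{-\sigma_0}$ as we wish. Since $\mathcal{D}$ preserves the range of $\Pi_j$, we have $\Pi_jw=w$.
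\end{proof}

We now transfer this singularity to a second-order system, by penalizing the constraint that a field be of the form $\nabla^{\ell-1}w$. The device is analogous to the approximation of the Kirchhoff plate by the Reissner--Mindlin plate.

Let $\mathbb{V}$ be the space of complex symmetric tensors of rank $\ell-1$ over $\R^n$. For a $\mathbb{V}$-valued function $u$ put
\[
\Curl u:=\nabla u-{\rm Sym}\,\nabla u,
\]
where ${\rm Sym}$ symmetrizes in all $\ell$ indices. For $K>0$ define
\begin{equation}\label{LK}
L_K:=\Delta-K\Curl^*\Curl .
\end{equation}
This system is associated with the form $\int(|\nabla u|^2+K|\Curl u|^2)$. So it is real symmetric and strongly elliptic in any real orthonormal basis of $\mathbb{V}$. If $\ell=2$, then $L_K=(1+\frac K2)\Delta-\frac K2\nabla\Div$. This is the Lam\'e system with $\mu=1+\frac K2$ and $2\mu+\lambda=1$.

\begin{lemma}\label{Lcurl}
Let $D=D_j$. For each $u\in H^1_0(D,\mathbb{V})$ there is $z\in H^\ell_0(D)$ with
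\[
\|u-\nabla^{\ell-1}z\|_{H^1(D)}\leq C_D\|\Curl u\|_{L^2(D)}.
\]
\end{lemma}

\begin{proof}
Extend $u$ by zero. Let $\xi\in\R^n\setminus\{0\}$ and $\eta\in\mathbb{V}$. If $\xi\otimes\eta$ is symmetric, then the contraction of $\eta$ with any vector orthogonal to $\xi$ vanishes. So the kernel of the symbol of $\Curl$ is the line spanned by $\xi^{\otimes(\ell-1)}$. Define $e\in H^1(\R^n,\mathbb{V})$ by letting $\widehat e(\xi)$ be the component of $\widehat u(\xi)$ orthogonal to this line. Then $\Curl(u-e)=0$. By Sobolev's inequality and Plancherel's theorem,
\[
\|e\|_{H^1(2\BB)}\leq C\|\nabla e\|_{L^2(\R^n)}\leq C\|\Curl u\|_{L^2}.
\]
Repeated use of Poincar\'e's lemma gives $g\in H^\ell(2\BB)$ with $u-e=\nabla^{\ell-1}g$. On the connected Lipschitz domain $O:=2\BB\setminus\overline D$ we have $\nabla^{\ell-1}g=-e$. After subtracting a polynomial of degree at most $\ell-2$, we may therefore assume $\|g\|_{H^\ell(O)}\leq C\|e\|_{H^1(O)}$. Extend $g|_O$ to $\widetilde g\in H^\ell(2\BB)$ with comparable norm. Then $z:=g-\widetilde g\in H^\ell_0(D)$, and $u-\nabla^{\ell-1}z=e+\nabla^{\ell-1}\widetilde g$.
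\end{proof}

\begin{proposition}\label{Psing}
For each $\varepsilon>0$ there are $j$, $K$, a real number $\gamma$ with $|\gamma-\frac{n-3}2|<\varepsilon$, and a nonzero $u\in C^\infty(\overline{\mathcal{C}_j}\setminus\{0\},\mathbb{V})$ such that
\[
L_Ku=0\ \text{ in }\mathcal{C}_j,\qquad u=0\ \text{ on }\partial\mathcal{C}_j\setminus\{0\},\qquad|u(X/2)|=2^\gamma|u(X)| .
\]
\end{proposition}

\begin{proof}
Fix $j$, $w$ and $\theta$ as in Lemma~\ref{Lpoly}, and write $D=D_j$. Let $\mathcal{Z}$ be the space of $u\in H^1(\BB,\mathbb{V})$ vanishing outside $D$, with the inner product $\int\langle\nabla u,\nabla v\rangle$. Define a bounded self-adjoint operator $S$ on $\mathcal{Z}$ by $(Su,v)=\int\langle\Curl u,\Curl v\rangle$. A function $u\in\mathcal{Z}$ solves $L_Ku=0$ in $D$ exactly when $(I+KS)u\perp H^1_0(D,\mathbb{V})$.

Decompose $H^1_0(D,\mathbb{V})=\mathcal{Z}_0\oplus\mathcal{Z}_1$ orthogonally, where $\mathcal{Z}_0:=\nabla^{\ell-1}H^\ell_0(D)$. Let $\pi_0,\pi_1$ be the orthogonal projections of $\mathcal{Z}$ onto these subspaces. Then $S\pi_0=\pi_0S=0$. By Lemma~\ref{Lcurl}, the operator $S_1:=\pi_1S|_{\mathcal{Z}_1}$ is positive and invertible. Put
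\[
Q_K:=I-\pi_0-(K^{-1}+S_1)^{-1}\pi_1(K^{-1}+S).
\]
Then $\pi_0(I+KS)Q_K=\pi_1(I+KS)Q_K=0$, and $Q_K$ fixes every null-solution of $L_K$ in $\mathcal{Z}$. So $Q_K$ is a projection onto the space of these null-solutions. That space is invariant under $\mathcal{D}$. Caccioppoli's inequality gives $\|\mathcal{D}u\|_{H^1}\leq C_K\|u\|_{L^2}$ on it, so $\mathcal{D}Q_K$ is compact. As $K\to\infty$,
\[
Q_K\longrightarrow Q_\infty:=I-\pi_0-S_1^{-1}\pi_1S\quad\text{in operator norm.}
\]

Consider $u_\infty:=\nabla^{\ell-1}w\in\mathcal{Z}$. It is nonzero, since $w\neq0$ vanishes on an open set. We have $Su_\infty=0$. Also $\pi_0u_\infty=0$, because $\Delta^\ell w=0$ in $D$. Hence
\[
\mathcal{D}Q_\infty u_\infty=\mathcal{D}u_\infty=2^{\ell-1}\theta\,u_\infty .
\]
Note that $\ell-1-\sigma_0=\frac{n-3}2$. Choose $j$ large, and then $K$ large. By \eqref{pert}, the operator $\mathcal{D}Q_K$ has an eigenvalue $\vartheta$ with $|\vartheta|=2^\gamma$ and $|\gamma-\frac{n-3}2|<\varepsilon$. An eigenvector $u$ lies in the range of $Q_K$, so $L_Ku=0$ in $D$ and $u(X/2)=\vartheta u(X)$. Extend $u$ to $\mathcal{C}_j$ by this relation. It is a weak solution with zero trace, and $\partial\mathcal{C}_j\setminus\{0\}$ is smooth. By boundary regularity for strongly elliptic systems \cite{ADN}, it is smooth on $\overline{\mathcal{C}_j}\setminus\{0\}$.
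\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
\emph{Failure for $p>\frac{2(n-1)}{n-3}$.} Here $\frac{n-1}p<\frac{n-3}2$. So we can choose $L=L_K$, $j$, $u$ and $\gamma$ as in Proposition~\ref{Psing} with
\begin{equation}\label{gamma}
\frac{n-1}p<\gamma<\frac{n-2}2 .
\end{equation}
There is $X_0\in\mathcal{C}_j$ such that
\begin{equation}\label{size}
|u(X)|\leq C|X|^{-\gamma},\qquad|u(2^iX_0)|=2^{-i\gamma}|u(X_0)|\neq0\quad(i\in\mathbb{Z}).
\end{equation}
If $n\in\{4,5\}$, then $\ell=2$ and $L$ is a Lam\'e system.

Let $\varphi$ be smooth with $\varphi(x)=-j|x|$ for $|x|\geq1$. Then $\Omega$ agrees with $\mathcal{C}_j$ outside a ball centered at the origin. Let $\zeta$ be smooth, equal to $0$ near the closure of this ball and to $1$ near infinity. The function $L(\zeta u)$ is smooth on $\overline\Omega$ and has bounded support. By the Lax--Milgram lemma there is $v$, in the closure of $C^\infty_0(\Omega)$ for the norm $\|\nabla v\|_{L^2}$, with $Lv=L(\zeta u)$. It belongs to $L^{2n/(n-2)}(\Omega)$ and is smooth on $\overline\Omega$. Rescaled interior and boundary estimates in dyadic annuli give $|v(X)|\leq C|X|^{-(n-2)/2}$ for large $|X|$.

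Put $U:=\zeta u-v$. Then $LU=0$ in $\Omega$, $U=0$ on $\partial\Omega$, and $|U(X)|\leq C(1+|X|)^{-\gamma}$. Hence $\N U(x)\leq C(1+|x|)^{-\gamma}$, which is in $L^p$. By \eqref{gamma} and \eqref{size}, $U(2^iX_0)\neq0$ for large $i$. So uniqueness fails for $(D_p)$.

For the bounded example take $D:=D_j$. The function $f:=u|_{\partial D}$, set equal to $0$ at the origin, is Lipschitz: it vanishes on the conical part of $\partial D$ and is smooth on the closed spherical part. By \eqref{size}, the nontangential maximal function of $u$ is comparable to $|X|^{-\gamma}$ near the vertex, for a large enough aperture. By \eqref{gamma}, it belongs to $L^2(\partial D)$ but not to $L^p(\partial D)$. The $L^2$-Dirichlet problem in $D$ has a unique solution \cite[Theorem 1.3]{Sh}. A solution with datum $f$ and maximal function in $L^p(\partial D)$ would therefore equal $u$, which is impossible.

\emph{Failure for $p<2$.} Take $\frac12<\nu<\frac1p$. Use polar coordinates $(r,\theta)$ in two of the variables, and let $x''\in\R^{n-2}$ denote the others. After a rotation, the wedge $\{0<\theta<\pi/\nu\}$ is a graph Lipschitz domain. Let $K_\nu$ be the modified Bessel function of the second kind, and let $0\neq\phi\in C^\infty_0(\R^{n-2}\setminus\{0\})$. Then
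\[
U:=\sin(\nu\theta)\int K_\nu(r|\xi|)e^{i\xi\cdot x''}\phi(\xi)\,d\xi
\]
is a nonzero harmonic function vanishing on both faces, and $|U|\leq Cr^{-\nu}(1+|X|)^{-n}$. So $\N U\in L^p$, and uniqueness fails.

\emph{Sufficiency of \eqref{range}.} Let $L$ be real symmetric, strongly elliptic and of second order, and let $p$ satisfy \eqref{range}. By \cite[Theorem 1.3]{Sh}, the $L^p$-Dirichlet problem is uniquely solvable in each bounded Lipschitz domain with connected boundary, and the $L^p$ norm of the nontangential maximal function is at most $C$ times that of the datum. In the proof given there, $C$ depends on the domain only through its Lipschitz character. So one constant serves all the domains $\Omega_R$ in \eqref{OmR}.

Surface measure on $G_R:=\Omega\cap\partial\Omega_R$ is a Carleson measure in $\Omega$, uniformly in $R$. For $U\in\HH^p$ it follows from \eqref{decay} and dominated convergence that
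\[
\|U\|_{L^p(G_R)}\leq C\|\N(U\mathbf{1}_{\Omega\setminus\Omega_R})\|_p\longrightarrow0\quad\text{as }R\to\infty .
\]
Apply Shen's estimate to $U_\sigma$ in $\Omega_R$, and let $R\to\infty$. This gives $\bN(U_\sigma)\leq C\|U_\sigma|_{\partial\Omega}\|_p$. Letting $\sigma\to0$ proves the estimate, and hence uniqueness, for $(D_p)$.

For existence, let $f\in L^p$. Let $u^R$ solve the Dirichlet problem in $\Omega_R$ with datum $f$ on $\partial\Omega\cap\partial\Omega_R$ and $0$ on $G_R$. By the uniform estimate and Fatou's lemma, a subsequence converges locally uniformly to some $U\in\HH^p$. Fix $r$. For large $R$, the function $u^R$ solves the $L^p$-Dirichlet problem in $\Omega_r$, with a datum which equals $f$ on $\partial\Omega\cap\partial\Omega_r$. By the Carleson measure property, these data are bounded in $L^p(G_r)$. Passing to a weak limit of the data, we see that $U$ has nontangential trace $f$ on $\partial\Omega\cap\partial\Omega_r$. Since $r$ is arbitrary, $U$ solves $(D_p)$.
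\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S.~Agmon, A.~Douglis, and L.~Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964), 35--92.

\bibitem{AM} P.~Auscher and M.~Mourgoglou, \emph{Representation and uniqueness for boundary value elliptic problems via first order systems}, Rev. Mat. Iberoam. 35 (2019), 241--315.

\bibitem{CV} W.~Cohn and I.~Verbitsky, \emph{Factorization of tent spaces and Hankel operators}, J. Funct. Anal. 175 (2000), 308--329.

\bibitem{CMS} R.~Coifman, Y.~Meyer, and E.\,M.~Stein, \emph{Some new function spaces and their applications to harmonic analysis}, J. Funct. Anal. 62 (1985), 304--335.

\bibitem{Dah} B.~Dahlberg, \emph{Poisson semigroups and singular integrals}, Proc. Amer. Math. Soc. 97 (1986), 41--48.

\bibitem{DK} B.~Dahlberg and C.~Kenig, \emph{$L^p$ estimates for the three-dimensional systems of elastostatics on Lipschitz domains}, Lecture Notes in Pure and Appl. Math. 122, Dekker, 1990, 621--634.

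\bibitem{DKPV} B.~Dahlberg, C.~Kenig, J.~Pipher, and G.~Verchota, \emph{Area integral estimates for higher order elliptic equations and systems}, Ann. Inst. Fourier 47 (1997), 1425--1461.

\bibitem{HMM} S.~Hofmann, J.\,M.~Martell, and S.~Mayboroda, \emph{Uniform rectifiability, Carleson measure estimates, and approximation of harmonic functions}, Duke Math. J. 165 (2016), 2331--2389.

\bibitem{Ka} T.~Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{Ma} J.\,J.~Mar\'in, \emph{The higher order regularity problem for elliptic systems with data in Banach function spaces}, arXiv:2611.14787.

\bibitem{MMMM} J.\,M.~Martell, D.~Mitrea, I.~Mitrea, and M.~Mitrea, \emph{On the $L^p$-Poisson semigroup associated with elliptic systems}, arXiv:1409.2614.

\bibitem{MNP} V.~Maz'ya, S.~Nazarov, and B.~Plamenevskii, \emph{On the singularities of solutions of the Dirichlet problem in the exterior of a slender cone}, Mat. Sb. 122(164) (1983), 435--457.

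\bibitem{DM} D.~Mitrea, \emph{Distributions, Partial Differential Equations, and Harmonic Analysis}, Springer, 2013.

\bibitem{PV} J.~Pipher and G.~Verchota, \emph{Dilation invariant estimates and the boundary G\r{a}rding inequality for higher order elliptic operators}, Ann. of Math. 142 (1995), 1--38.

\bibitem{Sh} Z.~Shen, \emph{The $L^p$ Dirichlet problem for elliptic systems on Lipschitz domains}, Math. Res. Lett. 13 (2006), 143--159; numbering as in arXiv:math/0411120.

\bibitem{St70} E.\,M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton Univ. Press, 1970.

\bibitem{St93} E.\,M.~Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton Univ. Press, 1993.

\bibitem{VV} G.~Verchota and A.~Vogel, \emph{Nonsymmetric systems and area integral estimates}, Proc. Amer. Math. Soc. 128 (2000), 453--462.

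\end{thebibliography}

\end{document}
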